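\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corollaryA}{Corollary A'}
\newtheorem*{corollaryB}{Corollary B'}
\newtheorem*{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{question}{Question}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\UU{\mathcal{U}}
\def\VV{\mathcal{V}}
\def\FF{\mathcal{F}}
\def\CC{\mathcal{C}}
\def\id{\mathrm{id}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Robust mixing for flows]{Robust topological mixing for partially hyperbolic $C^1$-flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^1$-open and dense set of partially hyperbolic flows consists of flows that either have a trapping region or are robustly topologically mixing. Nothing is assumed about the center bundle. This answers the question of Abdenur, Avila and Bochi for all partially hyperbolic flows. The main step is that, open and densely among flows with a strong unstable bundle, finitely many closed orbits have stable manifolds with dense union; in particular there are finitely many attractors. The same results hold for diffeomorphisms, where they extend theorems of Crovisier, Potrie and Sambarino from center dimension one to every center dimension.
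\end{abstract}

\maketitle

\section{Statement of the Results}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge3$. Vector fields on $M$ are of class $C^1$, and we use the $C^1$ topology. Abdenur, Avila and Bochi \cite{AAB} showed that the non-trivial isolated transitive sets of a generic flow are topologically mixing. They asked whether \emph{robustly} mixing flows are dense among the robustly transitive ones. We show that the answer is yes for partially hyperbolic flows, and that transitivity need not be assumed: the absence of trapping regions is enough.

For Anosov flows and hyperbolic attractors, mixing is open and dense by Field, Melbourne and T\"or\"ok \cite{FMT}. For diffeomorphisms the question was raised by Abdenur and Crovisier \cite{AC}. It has a positive answer when the center is one-dimensional (see \cite{BDU,AC}) and far from homoclinic tangencies \cite{ACS}. The closest result is that of Crovisier and Potrie \cite{CP}: open and densely among partially hyperbolic diffeomorphisms \emph{with one-dimensional center}, either there is a trapping region or the map is robustly mixing. They also obtain minimality of the strong foliations, which we do not address.

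We need some definitions. The flow of $X$ is denoted by $X^t$. It is \emph{topologically mixing} if, for all non-empty open sets $U$ and $V$, the set $X^t(U)$ meets $V$ for every large $t$. A property is \emph{robust} if it holds for all nearby flows. A \emph{trapping region} is a non-empty open set $U\ne M$ with $X^t(\overline U)\subset U$ for all $t\ge1$. Having one is an open condition, and it prevents transitivity.

If $X$ has no zeros, let $N=X^\perp$ be the normal bundle and $P^t\colon N\to N$ the linear Poincar\'e flow. We say that $X$ has a \emph{strong unstable bundle} if there are a continuous invariant splitting $N=E\oplus E^u$, with $E^u\ne0$, and constants $C,\lambda>1$ such that
$$
|P^tv|\ge C^{-1}\lambda^t\max\{1,|P^tw|\}
$$
for all $t\ge0$ and all unit vectors $v\in E^u_x$, $w\in E_x$. The flow is \emph{partially hyperbolic} if both $X$ and $-X$ have a strong unstable bundle. These are open conditions.

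\medskip

The main result is:

\begin{theoremA}
In an open and dense subset of the partially hyperbolic flows, every flow either has a trapping region or is robustly topologically mixing.
\end{theoremA}

\begin{corollaryA}
The robustly topologically mixing flows are open and dense among the partially hyperbolic robustly transitive flows.
\end{corollaryA}

Theorem A rests on a statement that needs only one strong bundle and no recurrence.

\begin{theoremB}
In an open and dense subset of the flows with a strong unstable bundle, every $X$ has finitely many hyperbolic closed orbits with the following property: for every $Y$ near $X$, the union of the stable manifolds of their continuations is dense in $M$.
\end{theoremB}

The basin of a transitive attractor is open, so the attractor must contain one of these orbits. Distinct transitive attractors are disjoint. Hence:

\begin{corollaryB}
In the open and dense set of Theorem B, the number of transitive attractors is finite and locally bounded.
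\end{corollaryB}

For partially hyperbolic diffeomorphisms with one-dimensional center, finiteness of attractors is due to Crovisier, Potrie and Sambarino \cite{CPS}. By suspension we remove the restriction on the center, both there and in the dichotomy of \cite{CP}:

\begin{theoremC}
Theorems A and B and their corollaries hold for $C^1$ diffeomorphisms of a closed connected manifold.
\end{theoremC}

The difficulty is that the center may have no dominated splitting and may carry zero exponents. We perturb the flow so that every strong unstable disc contains a Cantor set of orbits along which the derivative has a dominated splitting into lines. Further perturbations, at smaller and smaller scales, then remove the zero exponents one at a time.

Several ingredients are borrowed. The linear algebra is Millionshchikov's rotation method \cite{M}. Perturbing in many tiny tubes that meet every leaf goes back to Dolgopyat and Wilkinson \cite{DW}. Selecting a good point in each strong leaf is the idea of property SH of Pujals and Sambarino \cite{PS}, and the selection resembles Schmidt's game \cite{S}. The closing argument adapts Liao's \cite{L}. To pass from Theorem B to Theorem A we use the blenders of Bonatti and D\'{\i}az \cite{BD1,BD2} and an argument from \cite{ABCDW}. For volume-preserving maps, a center of arbitrary dimension was handled by a different method in \cite{ACW}.

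We do not settle the question of \cite{AAB} in full. Some robustly transitive flows, such as suspensions of the examples in \cite{BV}, have no strong bundle. Our proof needs one in order to find a nearly straight curve of definite size in the orbit of an arbitrary open set. What remains is:

\begin{question}
Is robust mixing dense among the robustly transitive flows that are not partially hyperbolic?
\end{question}

In the next section we prove Theorem B, and then Theorems A and C.

\section{The Proofs}

Put $k=d-1$. The \emph{index} $\ind\gamma$ of a hyperbolic closed orbit $\gamma$ is the number of its multipliers of modulus greater than one. A flow with a strong unstable bundle has a strong unstable foliation, whose tangent spaces project onto $E^u$. Its local leaves depend $C^1$-continuously on the point and on the flow, and have bounded curvature if the flow is smooth \cite{HPS}.

Most of our perturbations have the following form. Let $X$ be smooth, let $[0,\tau]\times D$ be a flow box, and let $h$ be a smooth diffeomorphism supported in the interior of $D$ and $C^1$-close to the identity. Put $h_t=\id+\zeta(t)(h-\id)$, where $\zeta$ is a smooth function equal to $0$ near $0$ and to $1$ near $\tau$. Replace $X=\partial_t$ by $\partial_t+\dot h_t\circ h_t^{-1}$. This composes the holonomy across the box with $h$. It changes $X$ by at most $C\|h-\id\|_{C^1}$, where $C$ depends only on $\tau$ and on $C^2$ bounds for the chart. We call this the \emph{kick} by $h$.

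\medskip

We begin with linear algebra. Let $A$ be an isomorphism between Euclidean spaces of dimension $k$, and let $V$ be a proper non-zero subspace. Write $A_{/V}$ for the map induced on the quotients by $V$ and $AV$, and put
$$
\Theta(A,V)=\|A_{/V}\|\,\|(A|_V)^{-1}\|.
$$
This quantity is submultiplicative, and it bounds the derivative at $V$ of the action of $A$ on the Grassmannian. Let $\FF=(V^1\subset\dots\subset V^{k-1})$ be a flag. In suitable orthonormal bases adapted to $\FF$ and $A\FF$, the map $A$ is upper triangular with positive diagonal entries $a_1,\dots,a_k$. We call them the \emph{diagonal entries of $A$ relative to $\FF$}. They satisfy $a_{j+1}/a_j\le\Theta(A,V^j)$.

\begin{lemma}\label{l.diag}
Let $A_n$, $n\ge0$, be upper triangular matrices with $\|A_n^{\pm1}\|\le L$, whose diagonal entries satisfy $a_j(n)\ge2a_{j+1}(n)>0$. Then there are upper triangular matrices $U_n$ with $\|U_n^{\pm1}\|\le C(L)$ and $A_nU_n=U_{n+1}\diag(a_1(n),\dots,a_k(n))$.
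\end{lemma}

\begin{proof}
We look for $U_n=(u_{ij}(n))$ with ones on the diagonal. For $i<j$ the equation reads
$$
u_{ij}(n)=\frac{a_j(n)}{a_i(n)}\,u_{ij}(n+1)+r_{ij}(n),
$$
where $r_{ij}(n)$ is a bounded combination of the $u_{i'j}(n)$ with $i'>i$. By descending induction on $i$, it has a bounded solution, given by a geometrically convergent series.
\end{proof}

\begin{lemma}\label{l.rotation}
Given $\eps>0$ and $L,\Lambda>1$, there is $\ell\ge1$ such that the following holds for all small $\alpha>0$. Let $A_0,\dots,A_{\ell-1}$ satisfy $\|A_i^{\pm1}\|\le L$, let $Q$ be any invertible matrix, and let $(V^j)$ be a flag. Then there are $B_0,\dots,B_\ell$, with $\|B_i-I\|\le\eps$, such that $A=QB_\ell A_{\ell-1}B_{\ell-1}\cdots A_0B_0$ satisfies
\begin{align*}
\Theta(A,V)&\le1/\Lambda &&\text{if $V$ is $2\alpha$-close to some $V^j$,}\\
|Av|&\ge\alpha\|Q\|\,|v| &&\text{if $\R v$ is $2\alpha$-close to $V^1$.}
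\end{align*}
\end{lemma}

\begin{proof}
Let $\sigma_1\ge\dots\ge\sigma_k$ be the singular values of a matrix $Q$, and let $S^j$ be the span of its first $j$ singular directions. For a $j$-plane $V$ we have $\Jac(Q|_V)\ge\sigma_1\cdots\sigma_j|\langle V,S^j\rangle|$, the scalar product being taken in $\wedge^j\R^k$. Given two flags, an arbitrarily small rotation of one of them makes all these scalar products non-zero. By compactness there is $\Gamma=\Gamma(\eps)$ with the following property. For every $Q$ and every flag $(V^j)$ there is a rotation $B$, with $\|B-I\|\le\eps$, such that
$$
\Jac(Q|_V)\ge\sigma_1\cdots\sigma_j/\Gamma\quad\text{whenever $V$ is $\Gamma^{-1}$-close to $BV^j$.}
$$
For such $V$ we get $\|(Q|_V)^{-1}\|\le\Gamma/\sigma_j$ and $\|Q_{/V}\|\le\Gamma\sigma_{j+1}$. So $\Theta(Q,V)\le\Gamma^2$.

Put $\eps'=\eps/k$ and choose $\ell_0$ with $e^{\eps'(\ell_0-1)}\ge2\Gamma^2$. Take $\ell=n\ell_0$ and split the $A_i$ into $n$ blocks of length $\ell_0$. At the start of each block, insert the above rotation for the current flag and the product of the block. At the other $\ell_0-1$ places, insert $\diag(e^{-\eps'},\dots,e^{-k\eps'})$, written in an orthonormal basis adapted to the current flag. These last matrices do not move the flags. So the diagonal entries of each perturbed block satisfy $a_j\ge2a_{j+1}$.

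By Lemma \ref{l.diag}, the product $A'$ of the perturbed blocks satisfies $\Theta(A',V^j)\le C2^{-n}$, with $C$ independent of $n$. Fix $n$ so that this is at most $1/(2\Gamma^2\Lambda)$. Let $B_\ell$ be the rotation associated with $Q$ and the flag $(A'V^j)$. Since $\|A'^{\pm1}\|$ is bounded, both conclusions hold for small $\alpha$.
\end{proof}

Let $\CC(\alpha)\subset\R^k$ be the cone of vectors whose angle with the line spanned by $(1,\dots,1)$ is at most $\alpha$. We take $\alpha$ so small that every coordinate of every $v\in\CC(\alpha)$ has modulus at least $|v|/2k$.

\begin{definition}
Let $\Omega\subset\R^k$ be compact, and let $G$ be a map defined on its closed $\delta_0$-neighborhood $\Omega'$. Two points are \emph{$n$-close} if $|G^ly-G^lx|\le\delta_0$ for $0\le l\le n$. A non-empty compact set $K$ is \emph{$\beta$-branching} if:
\begin{itemize}
\item $G^n(K)\subset\Omega$ for all $n\ge0$, and $y-x\in\CC(\alpha/2)$ for all $x,y\in K$;
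\item for all $x\in K$ and $n\ge0$, some $y\in K$ is $n$-close to $x$ and satisfies $|G^ny-G^nx|\ge\beta$.
\end{itemize}
\end{definition}

The first half of the proof of Theorem B is:

\begin{proposition}
Let $\UU$ be a non-empty open set of flows with a strong unstable bundle. There exist:
\begin{itemize}
\item a non-empty open set $\VV\subset\UU$;
\item a finite union $\Sigma\subset M$ of disjoint smooth discs, identified with disjoint balls of $\R^k$, each of them labelled by a flag;
\item a compact set $\Omega\subset\Sigma$ and small numbers $\alpha,\beta,\delta_0>0$,
\end{itemize}
with the following properties. Each $Y\in\VV$ is transverse to $\Sigma$. Its first return map $G=G_Y$ to $\Sigma$ is $C^1$ near $\Omega'$ and depends continuously on $Y$. The return time and $\|(DG)^{\pm1}\|$ are uniformly bounded on $\Omega'$. Moreover:
\begin{enumerate}
\item[(a)] On $\Omega'$, the derivative $DG$ maps $\CC(\alpha)$ into $\CC(\alpha/2)$ and expands its vectors by a factor at least $4$.
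\item[(b)] Suppose that $G^nx\in\Omega$ for all $n\ge0$. Let $a_i(x,n)$ be the diagonal entries of $DG(G^nx)$ relative to the image under $DG^n(x)$ of the label at $x$. Then $a_1(x,n)\ge4$ and $a_i(x,n)\ge2a_{i+1}(x,n)$.
\item[(c)] Every non-empty open $Y$-invariant set contains a $\beta$-branching set.
\end{enumerate}
\end{proposition}

To prove it, fix a smooth $X\in\UU$ whose closed orbits are all hyperbolic. After rescaling time, none of them has period less than $10$. Let $L$ bound $\|P^t\|$ for $|t|\le1$. Fix a small $\eps>0$, and take $\ell$ and $\alpha$ from Lemma \ref{l.rotation} with $\Lambda=20L^2$. We shall fix a large integer $T_0$, and then let a radius $\rho$ tend to $0$. Put
$$
s=\log(1/\rho),\qquad p=s^{-k-1},\qquad R=s^{2k+8},\qquad T=\lceil3\log R/\log\lambda\rceil.
$$
Until the Proposition is proved, the positive constants $c,C$ are independent of $T_0$ and $\rho$, while the symbols $O(\cdot)$ and $o(\cdot)$ may depend on $T_0$. Note that $L^T=s^{O(1)}$. So, at scale $\rho$ and for times of order $T$, the holonomies of $X$ are affine up to errors $\rho^2s^{O(1)}$. We identify normal spaces at nearby points by local trivializations, and write $D(z,r)$ for the exponential image of the ball of radius $r$ in $N_z$.

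A \emph{site} is a point $z$ together with a flag of $N_z$, called its label. Apply Lemma \ref{l.rotation} to the label, with $A_i=P^1|N_{X^iz}$ and $Q=P^{T+1}|N_{X^\ell z}$. The \emph{device} at $z$ consists of the kicks by
$$
w\mapsto w+\chi(w/\kappa_0\rho)(B_i-I)w
$$
on the normal discs at $X^iz$, for $0\le i\le\ell$, in flow boxes of length $1/2$. Here $\chi$ is a standard bump function. We choose $\kappa_0$ and then $\kappa$, depending only on $L$ and $\ell$, so that:
\begin{itemize}
\item the device is supported in the tube $X^{[0,\ell+1]}(D(z,\rho))$;
\item orbits starting in $D(z,3\kappa\rho)$ stay in the tube while crossing the device, and see only the linear parts of the kicks.
\end{itemize}
The holonomy across the device therefore has second derivatives bounded independently of $\rho$ on $D(z,3\kappa\rho)$. The $C^1$ size of a device is at most $\eps$ times a constant that depends only on $X$. We choose $\eps$ so that any family of devices with disjoint tubes gives a flow in $\UU$ close to $X$.

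A \emph{segment} is a geodesic arc of length at most $\sqrt\rho$ whose angle with $X$ is at least $\pi/4$. A point $y$ \emph{touches} the site $z$ if $d(X^ty,z)\le3\rho$ for some $t\in[0,2]$. It \emph{hits $z$ with the flag $\FF$} if, for some $t\in[0,1]$, we have $d(X^ty,z)\le\kappa\rho/2$ and $P^t\FF$ is $\alpha/4$-close to the label of $z$. A segment touches or hits a site if one of its points does. The points of a segment that touch a given site form a set of diameter at most $C\rho$.

\begin{lemma}\label{l.sites}
For small $\rho$ there is a finite set of sites such that:
\begin{enumerate}
\item[(S1)] if $z,z'$ are sites and $|t|,|t'|\le T_0$, then $d(X^tz,X^{t'}z')>s\rho$, unless $z=z'$ and $|t-t'|<1$;
\item[(S2)] a segment of length $m\rho$ touches at most $\nu(m)=C\min\{1+m/s,\ p(m+R)\}$ sites;
\item[(S3)] a segment of length $m\rho$ with $m\ge R$ hits at least $cpm$ sites with any given flag.
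\end{enumerate}
\end{lemma}

\begin{proof}
Take a Poisson process on the flag bundle of $N$, with intensity $p\rho^{-k}$ times the volume. Delete every point that violates (S1), either with itself or with another point of the process. Then (S1) holds. It implies that points touching distinct sites are at distance at least $s\rho/2$, which gives the first bound in (S2). For the other claims it suffices to consider segments of length $R\rho$.

Fix such a segment and a flag $\FF$. Mark points $y_i$ on the segment, spaced $C\rho$ apart, so that no two of them can touch the same site. We define two families of indicator variables.

Let $Z_i'=1$ if some Poisson point lies within $C'\rho$ of $X^{[0,2]}(y_i)$, where $C'$ is a large constant. Then $\mathbb EZ_i'\le Cp$. By (S1), each of these regions contains at most one site. So $\sum Z_i'$ bounds the number of sites touched.

Let $Z_i=1$ if $y_i$ hits a surviving point with $\FF$, the tolerances $\kappa\rho/2$ and $\alpha/4$ being halved. There are finitely many closed orbits of period at most $2T_0+1$, and they are hyperbolic. A point that violates (S1) with itself lies within $O(s\rho)$ of one of them, and this affects only $O(s)$ indices $i$. A given point violates (S1) with another one with probability $O(ps^k)=o(1)$. Hence $\mathbb EZ_i\ge cp$ for all but $O(s)$ indices.

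The variables $Z_i$ and $Z_i'$ depend only on the process within $O(s\rho)$ of the orbit arc $X^{[-3T_0,3T_0]}(y_i)$. Each of these regions meets $O(s)$ of the others. So the indices split into $O(s)$ classes, within each of which the variables are independent. By Hoeffding's inequality, the sum over one class deviates from its mean by more than $s\sqrt R$ with probability at most $2e^{-2s^2}$. Since $s^2\sqrt R=o(pR)$, we obtain
$$
\sum Z_i'\le CpR\qquad\text{and}\qquad\sum Z_i\ge cpR
$$
outside an event of probability $O(se^{-2s^2})$.

A $\rho^2$-net in the space of pairs (segment of length $R\rho$, flag) has $e^{O(s)}$ elements. So with positive probability both bounds hold for the whole net. The room left in the tolerances extends the conclusions to all pairs.
\end{proof}

The next lemma says that a short segment can be steered to a site without touching other sites on the way. We write $v^u$ for the $E^u$-component of $v$.

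\begin{lemma}\label{l.route}
Given $c_0>0$, the following holds if $T_0$ is large and $\rho$ is small. Let $v\in N_y$ satisfy $c_0\rho\le|v|\le\rho/c_0$ and $|v^u|\ge c_0|v|$. Put $\sigma_t(\tau)=\exp_{X^ty}(\tau P^tv)$ for $|\tau|\le1$. Assume that $\sigma_t$ touches no site for integers $0\le t\le T_0/3$. Call $\tau$ \emph{free} if $\sigma_t(\tau)$ touches no site for integers $0\le t\le T-T_0/3$.

Then, for any flag, there are two sites that $\sigma_T$ hits with that flag, each at a parameter $\tau'\in[-\frac12,\frac12]$ such that all $\tau$ with $|\tau-\tau'|\le L\rho/|P^Tv|$ are free.
\end{lemma}

\begin{proof}
Put $m_t=|P^tv|/\rho$. Then $m_0\ge c$ and $m_t\ge c\lambda^{t-t'}m_{t'}$ for $t\ge t'$. In particular $R^2\le m_T\le s^{O(1)}$. By (S3), the middle half of $\sigma_T$ hits at least $cpm_T$ sites with the given flag. We call them targets, and fix a hitting parameter for each.

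A site touched by $\sigma_t$ is touched in a parameter interval of length at most $C/m_t$. The targets it spoils are therefore touched by a piece of $\sigma_T$ of length $C\rho m_T/m_t$. So time $t$ spoils at most $\nu(2m_t)\,\nu(Cm_T/m_t)$ targets.

If $m_t\ge R$, use the second bound in (S2) for the first factor and the first bound for the second factor. If $m_t<R$, then $m_T/m_t\ge R$, and we do the opposite. In both cases the product is at most
$$
Cpm_T\Big(\frac{m_t}{m_T}+\frac1{m_t}+\frac1s\Big).
$$
The sum over $T_0/3<t\le T-T_0/3$ is at most $Cpm_T(\lambda^{-T_0/3}+T/s)$. For large $T_0$ and small $\rho$, this is less than half the number of targets.
\end{proof}

\begin{proof}[Proof of the Proposition]
Place a device at each site of Lemma \ref{l.sites}. The tubes are disjoint by (S1), so we get a smooth flow $X_1\in\UU$. Let $\Sigma$ be the union of the discs $D(z,3\kappa\rho)$, and let $F$ be the first return map of $X_1$ to $\Sigma$. On each disc take exponential coordinates in which the line $V^1$ of the label is spanned by $(1,\dots,1)$.

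Call \emph{admissible} a $C^1$ arc of length $\kappa\rho$ in some $D(z,2\kappa\rho)$ whose tangent lines lie in $\CC(\alpha/2)$ and are $\sqrt\rho$-close to one another.

Follow an admissible arc through its device up to time $\ell+1$. It is then $O(\rho^{3/2})$-close to a segment $\sigma_0$ as in Lemma \ref{l.route}. Indeed, $\|Q|_E\|=o(\|Q\|)$, so the second conclusion of Lemma \ref{l.rotation} gives $|v^u|\ge c_0|v|$ with $c_0$ independent of $T_0$. The assumption on the times $t\le T_0/3$ follows from (S1). For $t\le T$, the $X$-orbits of the points of the arc pass within $o(\rho)$ of the corresponding points of $\sigma_t$.

Apply Lemma \ref{l.route} with the flag $A\FF$, where $\FF$ is the label of $z$ and $A$ is the product in Lemma \ref{l.rotation}. We get two disjoint subarcs, the \emph{children}, which $X$ carries, after the device, onto arcs of length $2\kappa\rho$ in discs $D(z',\frac74\kappa\rho)$. On the way their orbits cross no disc $D(z'',2\rho)$ centered at a site. Up to time $T-T_0/3$ this is because the parameters are free. Afterwards the orbits are $O(\rho)$-close to the backward orbit of $z'$, and (S1) applies. So these are also orbits of $X_1$, and they realize the first return to $\Sigma$.

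Let $\Omega$ be the closure of the union of all children of all admissible arcs. On each child,
$$
DF=P^tA+O(\rho s^{O(1)}),
$$
where $t\in[0,1]$ is the time of the hit. Hence $\Theta(DF,V)\le1/10$ for every $V$ that is $\alpha$-close to a member of $\FF$. Also $DF$ sends $\FF$ within $\alpha/4+o(1)$ of the label of $z'$. It follows that:
\begin{itemize}
\item $DF$ maps the $\alpha$-neighborhood of $\FF$ into the $\frac25\alpha$-neighborhood of the label of $z'$;
\item $DF$ expands the vectors of $\CC(\alpha)$ by a factor at least $5$, since $\|Q\|\to\infty$;
\item the tangent lines of the image of a child are $\sqrt\rho/2$-close to one another.
\end{itemize}

Now fix $\rho$. Take $\delta_0$ small, and let $\VV$ be a small neighborhood of $X_1$. Then (a) and (b) hold. Moreover, for $Y\in\VV$, each child contains a subarc that $G_Y$ maps onto an admissible arc. Iterating, we get a binary tree of nested arcs inside any admissible arc. Let $K$ be its limit set.

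The two children of an arc go to different discs, so their distance is bounded below. Fix $m$ with $4^{-m}\kappa\rho\le\delta_0$. Given $x\in K$ and $n\ge0$, take $y\in K$ whose branch separates from that of $x$ at time $n+m$. Then $y$ is $n$-close to $x$, and $|G^ny-G^nx|$ is bounded below by a constant $\beta$. So $K$ is $\beta$-branching.

It remains to find an admissible arc in every non-empty open invariant set. Such a set contains a strong unstable ball of radius $1$. We show that, for $X_1$, every such ball contains an arc that flows onto an arc satisfying the admissibility conditions with room to spare. By compactness and continuity of the local leaves, the same then holds for all $Y\in\VV$, after shrinking $\VV$.

Consider a ball of radius $\sqrt s\,\rho$ in a strong unstable leaf of $X_1$. Say that a point $y$ of it is bad if $d(X^ty,z)\le s^{1/4}\rho$ for some site $z$ and some $|t|\le T_0/2$. By (S1), the bad points form a set of diameter $O(s^{1/4}\rho)$. So there is a sub-ball of radius $\sqrt s\,\rho/4$ without bad points. It follows $X$ during time $T_0/2$. Since $T_0$ is large, its image again contains a ball of radius $\sqrt s\,\rho$.

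Repeat this many times. We obtain balls without bad points that are arbitrarily $C^1$-close to strong unstable leaves of $X$. These leaves have bounded curvature. So the balls contain arcs that, projected along the flow to a normal disc, have length $\rho$ and tangent lines $O(\rho)$-close to one another and close to $E^u$. Apply Lemma \ref{l.route} to such an arc, with a flag whose first line is spanned by $P^Tv$. As above, a subarc flows onto an arc of length $2\kappa\rho$ in some $D(z',\frac74\kappa\rho)$. Its tangent lines lie in $\CC(\alpha/3)$ and are $\rho s^{O(1)}$-close to one another. This proves (c).
\end{proof}

From now on $\VV$, $\Sigma$, $\Omega$, $\alpha$ and $\delta_0$ are fixed. Suppose that $x$ and $y$ are $n$-close points of a branching set. By (a), the differences $\Delta_l=G^ly-G^lx$ lie in $\CC(\alpha/2)$ for $l\le n$, and $|\Delta_{l+1}|\ge2|\Delta_l|$ for $l<n$. We now show that branching sets can avoid the walls of a very fine grid.

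\begin{lemma}\label{l.walls}
Let $F$ be the return map of a smooth flow in $\VV$, and let $\beta>0$. There is $\theta>0$ such that, for every small $\xi>0$, there is $\beta'>0$ with the following property. Let $G=G_Y$, with $Y\in\VV$, satisfy $\sup_{\Omega'}|G-F|\le\theta\xi$. Then every $\beta$-branching set $K$ for $G$ contains a $\beta'$-branching set $K'$ such that, for $x\in K'$ and $n\ge1$, all coordinates of $G^nx$ are at distance at least $\theta\xi$ from $\xi\Z$.
\end{lemma}

\begin{proof}
Put $r=\theta\xi$. In this proof, constants depend only on $F$, $\beta$ and the data of the Proposition.

We first need a distortion estimate. Let $x,y\in K$ be $n$-close. Let $\pi_n$ be the orthogonal projection onto the axis of the cones, and put $\pi_l=\pi_{l+1}\circ DF(G^lx)$ for $l<n$. Put $\mu=\mu(x,l,n)=\|\pi_l\|^{-1}$, so that $\mu\ge C^{l-n}$. We claim that
\begin{equation}\label{e.dist}
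|\Delta_l|\le C(\mu|\Delta_n|+r)\qquad\text{and}\qquad\mu|\Delta_n|\le C(|\Delta_l|+r).
\end{equation}
By (a), $\pi_i$ does not vanish on $\CC(\alpha)\setminus\{0\}$. So $|\pi_iv|\ge c\|\pi_i\||v|$ on $\CC(\alpha/2)$, and hence $\|\pi_i\|\le C2^{l-i}\|\pi_l\|$ for $i\ge l$. Since $\Delta_{i+1}=DF(G^ix)\Delta_i+O(|\Delta_i|^2+r)$, the numbers $u_i=|\pi_i\Delta_i|$ satisfy
$$
|u_{i+1}-u_i|\le C|\Delta_i|\min\{u_i,u_{i+1}\}+Cr\|\pi_i\|.
$$
As $\sum_{i\le n}|\Delta_i|\le2\delta_0$, each of $u_l,u_n$ is at most $C$ times the other plus $Cr\|\pi_l\|$. This is \eqref{e.dist}.

Next we show that $K$ branches at every scale above $r$. There is $C_0\ge1$ such that:
\begin{itemize}
\item[$(*)$] for $x\in K$, $n\ge0$ and $t\in[C_0r,\beta]$, some $y\in K$ is $n$-close to $x$ and satisfies $t/C_0\le|G^ny-G^nx|\le t$.
\end{itemize}
Indeed, for $m\ge n$ let $y_m$ be given by the branching property at time $m$, and put $d_m=|G^ny_m-G^nx|$. Then $d_n\ge\beta$ and $d_m\to0$. Applying \eqref{e.dist} to $y_m$ and $y_{m+1}$, between the times $n$ and $m$, gives $d_m\le C(d_{m+1}+r)$. The first $m$ with $d_m\le t$ proves $(*)$.

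Let $n_0$ be a large integer. Put $m=\lceil\log_2(kn_0+2)\rceil$ and $t_i=(8C_0)^{-i}\xi/20$. We take $\theta$ small in terms of $n_0$. Let $x\in K$, and let $n$ be a positive multiple of $n_0$. Apply $(*)$ successively at the scales $t_0,\dots,t_{m-1}$, each time to all the points already obtained. This gives $2^m$ \emph{candidates} in $K$. They are $n$-close to one another, and their $n$-th iterates are $t_m$-separated and lie within $\xi/10$ of $G^nx$.

Fix a time $l\in(n-n_0,n]$ and a coordinate. By \eqref{e.dist}, this coordinate of $G^ly$, for a candidate $y$, differs from that of every other candidate by at least $3\eps_l(y)$, where
$$
\eps_l(y)=c\,\mu(y,l,n)\,t_m.
$$
It also differs by at most $\xi/5$. So at most one candidate $y$ has this coordinate within $\eps_l(y)$ of $\xi\Z$. There are $kn_0$ pairs of a time and a coordinate, so two candidates escape all these exclusions. Call them the successors of $x$ at stage $n$.

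Start from any point of $K$ at stage $n_0$, and pass to successors at the stages $n_0,2n_0,\dots$. The moves made after stage $n$ displace the $n$-th iterate by at most $2^{-n_0}\xi$ in total. So every branch converges. Let $K'\subset K$ be the compact set of limits.

By \eqref{e.dist}, these later moves displace the $l$-th iterate of a successor $y$ by at most $C(\mu(y,l,n)2^{-n_0}\xi+r)$. Since $\xi/t_m$ grows only polynomially in $n_0$, this is less than $\eps_l(y)/2$ if $n_0$ is large and $\theta$ is small. Also $\eps_l(y)/2\ge\theta\xi$ for small $\theta$. So the orbits of $K'$ avoid the walls as required.

Finally, two branches that separate at stage $n$ give $n$-close points whose $n$-th iterates are at least $t_m/2$ apart. Hence $K'$ is $\beta'$-branching with $\beta'=C^{-n_0}t_m/2$.
\end{proof}

We can now finish the proof of Theorem B.

\begin{proof}[Proof of Theorem B]
Call a non-empty open invariant set \emph{$\Pi$-bad} if none of its orbits converges in the future to a closed orbit of period at most $\Pi$. Put $a_{k+1}=0$. We prove the following statement by induction on $j=1,\dots,k+1$.

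\begin{itemize}
\item[$(H_j)$] There are a non-empty open set $\VV_j\subset\VV$ and constants $\Pi,J,\beta$ such that, for $Y\in\VV_j$, every $\Pi$-bad set contains a $\beta$-branching set whose points $x$ satisfy $\prod_{l=n}^{n+J-1}a_j(x,l)\ge2$ for all large $n$.
\end{itemize}

The Proposition gives $(H_1)$. Statement $(H_{k+1})$ says that the flows in $\VV_{k+1}$ have no $\Pi$-bad set. So the points converging to closed orbits of period at most $\Pi$ are dense. Choose $X\in\VV_{k+1}$ with only hyperbolic closed orbits. It has finitely many closed orbits of period at most $\Pi+1$, and their continuations include all closed orbits of period at most $\Pi$ of nearby flows. This proves the theorem. It remains to deduce $(H_{j+1})$ from $(H_j)$.

\smallskip
\emph{The perturbation.} Take a smooth flow in $\VV_j$, with return map $F$, and let $\theta$ be given by Lemma \ref{l.walls}. We choose constants in the following order: $\eta$, $b$ and $\delta$ small, then $J'$ large, then $\xi$ small.

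Let $\phi$ be a smooth $1$-periodic function with $|\phi|\le2b$ and $|\phi'|\le Cb/\theta$, such that $\phi'=e^b-1$ at distance at least $\theta$ from $\Z$. Kick the flow along $\Sigma$ by
$$
h(x)=x+\xi\,\big(\phi(x_1/\xi),\dots,\phi(x_k/\xi)\big),
$$
multiplying the displacement by a fixed cutoff function equal to $1$ near $\Omega'$. For small $b$ the new flow lies in $\VV_j$, and its return map is $F\circ h$. Let $\VV_{j+1}\subset\VV_j$ be a very small neighborhood of it. Below, $o(1)$ tends to $0$ as $\xi\to0$ and $\VV_{j+1}$ shrinks. The constants $C$ are independent of $\eta,b,\delta,J',\xi$.

Let $Y\in\VV_{j+1}$ and $G=G_Y$. We have $|G-F|\le Cb\xi\le\theta\xi$ and $\|DG-DF\|\le Cb/\theta$ on $\Omega'$. Let $O$ be a $\Pi'$-bad set, where $\Pi'\ge\Pi$ exceeds $J'$ times the maximal return time. By $(H_j)$ and Lemma \ref{l.walls}, the set $O$ contains a $\beta'$-branching set $K'$ whose orbits avoid the walls and satisfy the inequality in $(H_j)$. Fix $x\in K'$ and put $x_n=G^nx$. Then
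$$
DG(x_n)=e^bDF(x_n)+o(1)\qquad\text{for }n\ge1.
$$

\smallskip
\emph{Charts.} Let $\bar a_i(n)$ be the geometric mean of $a_i(x,n),\dots,a_i(x,n+J-1)$, and put $D_n=\diag(\bar a_1(n),\dots,\bar a_k(n))$. Then $\bar a_i(n)\ge2\bar a_{i+1}(n)$, and $\bar a_j(n)\ge2^{1/J}$ for large $n$. For $i\le k$, the products of $a_i$ and of $\bar a_i$ over any interval of times differ by a bounded factor. So Lemma \ref{l.diag}, followed by a bounded rescaling of the axes, gives matrices $\Phi_n$ with
$$
\|\Phi_n^{\pm1}\|\le C\qquad\text{and}\qquad DG(x_n)\Phi_n=\Phi_{n+1}D_n.
$$
Put $\Psi_n(w)=x_n+\Phi_nw$ and $g_n=\Psi_{n+1}^{-1}\circ G\circ\Psi_n$. We use the maximum norm for $w$, and write $w=(w^u,w^s)\in\R^j\times\R^{k-j}$. For $|w|\le\delta$,
\begin{equation}\label{e.charts}
\|Dg_n(w)-D_n\|\le\eta\qquad\text{and}\qquad|g_n(w)-e^{-b}D_nw|\le C|w|^2+o(1).
\end{equation}
The set $O$ is open and invariant. By the first estimate and the usual graph transform, for all large $n$ it contains the image under $\Psi_n$ of the graph of a $1$-Lipschitz map $\psi_n\colon[-\delta,\delta]^j\to\R^{k-j}$ with $\psi_n(0)=0$.

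We claim that, for all large $n$,
\begin{equation}\label{e.gain}
\prod_{l=n}^{n+J'-1}\bar a_{j+1}(l)\ge e^{bJ'/2}.
\end{equation}
This gives $(H_{j+1})$, with a multiple of $J'$ in place of $J$. Suppose that \eqref{e.gain} fails for some large $n$. We shall find a point of $O$ that converges to a short closed orbit.

\smallskip
\emph{Closing up.} Put $c_l=e^{-3b/4}\bar a_{j+1}(l)$. The product of the $c_l$ over the window is at most $e^{-bJ'/4}$. As in Pliss' lemma, at least $bJ'/C$ times $m$ in the window satisfy
$$
c_m\cdots c_{l-1}\le1\qquad\text{for all }l\in(m,n+J'].
$$
Since $J'$ is large, two such times $m<m'$ have the property that $\Psi_m^{-1}\circ\Psi_{m'}$ is $b\delta/100$-close to the identity, in the $C^1$ sense, on the unit box. Replace $g_{m'-1}$ by $\Psi_m^{-1}\circ G\circ\Psi_{m'-1}$. Then extend $g_l$, $D_l$ and $c_l$ periodically from $m\le l<m'$ to all $l\ge m$.

Define $q_{m'}=1$ and $q_l=\min\{1,q_{l+1}/c_l\}$ for $m\le l<m'$. (If $j=k$, then $c_l=0$ and $q_l=1$.) By the choice of $m$ we have $q_m=1$, so $q_l$ also extends periodically. Moreover $C^{-J'}\le q_l\le Cq_{l+1}$, and
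\begin{equation}\label{e.rates}
e^{-b}\bar a_{j+1}(l)\,q_l\le e^{-b/4}q_{l+1},\qquad e^{-b}\bar a_j(l)\,q_l\ge(1+b)\,q_{l+1}.
\end{equation}
For the second inequality, use $\bar a_j(l)\ge2^{1/J}$ if $q_l=1$, and $c_l\le\bar a_j(l)/2$ otherwise.

Let $B_l=\{|w|\le\delta q_l\}$ and write $g_l(w)=e^{-b}D_lw+e_l(w)$. By \eqref{e.charts} and the order of our choices, $|e_l|\le b\delta q_{l+1}/10$ on $B_l$. Consider the map $(w_l)\mapsto(\tilde w_l)$ given by
\begin{gather*}
\tilde w^u_l=(e^{-b}D^u_l)^{-1}\big(w^u_{l+1}-e^u_l(w_l)\big),\\
\tilde w^s_{l+1}=e^{-b}D^s_lw^s_l+e^s_l(w_l),\qquad\tilde w^s_m=\psi_m(w^u_m).
\end{gather*}
By \eqref{e.rates}, it sends the compact convex set $\prod_{l\ge m}B_l$ continuously into itself. By the Schauder--Tychonoff theorem it has a fixed point. This is a sequence with $w_l\in B_l$ and $w_{l+1}=g_l(w_l)$, which represents the orbit of a point of $O$.

\smallskip
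\emph{Convergence.} Put $v_l=w_{l+m'-m}-w_l$. Then $v_{l+1}=M_lv_l$ with $\|M_l-D_l\|\le2\eta$. Let $\mathcal K_i$ be the cone of vectors whose norm is attained by one of the first $i$ coordinates. The matrices $M_l$ preserve each of these cones. There are three cases.
\begin{itemize}
\item Some $v_l$ lies in $\mathcal K_j$. These vectors are uniformly expanded, and the sequence $(v_l)$ is bounded. So $v_l=0$.
\item No $v_l$ lies in $\mathcal K_{j+1}$. Then $|v_{l+1}|\le(\bar a_{j+2}(l)+2\eta)|v_l|\le\frac23c_l|v_l|$. So $v_l$ tends to $0$ exponentially.
\item For all large $l$, the vector $v_l$ lies in $\mathcal K_{j+1}\setminus\mathcal K_j$. Then its norm is attained by its $(j+1)$-th coordinate, whose sign does not change. Along the times $l\equiv m\bmod(m'-m)$, the $(j+1)$-th coordinate of $w_l$ is eventually monotone and bounded. So $\sum|v_l|$ converges along these times.
\end{itemize}
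In every case $w_{m+i(m'-m)}$ converges as $i\to\infty$. Thus a point of $O$ converges to a closed orbit of period at most $\Pi'$. This contradiction proves \eqref{e.gain}.
\end{proof}

For Theorem A we use the following known results.
\begin{itemize}
\item In an open set of flows without trapping regions, the transitive flows are dense. This follows from Conley's theory and the connecting lemma for pseudo-orbits \cite{BC}; see \cite[\S2.3]{STW} for the statement for vector fields. It is not needed for Corollary A'.
\item \emph{Connecting lemma} \cite{H,WX}. Let $X$ be transitive, and let $y\in W^u(\gamma)\setminus\gamma$ and $y'\in W^s(\gamma')\setminus\gamma'$, where $\gamma,\gamma'$ are hyperbolic closed orbits. An arbitrarily small perturbation, supported away from $\gamma\cup\gamma'$, creates an orbit that coincides with the orbit of $y$ in the far past and with the orbit of $y'$ in the far future.
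\item \emph{Franks' lemma} for flows \cite{BGV}. Small changes of the linear Poincar\'e flow along a closed orbit are realized by small perturbations of the flow. If the period is large, such a change can make the multipliers real and of distinct moduli, while changing the Lyapunov exponents little \cite{BGV}.
\end{itemize}

Write $\gamma\prec\gamma'$ if the closure of $W^s(\gamma')$ contains $W^s(\gamma)$. This relation is transitive.

\begin{lemma}\label{l.link}
Let $\UU$ be an open set of partially hyperbolic flows without trapping regions, on which two hyperbolic closed orbits $\gamma,\gamma'$ have continuations. Then $\gamma\prec\gamma'$ for all flows in some non-empty open subset of $\UU$.
\end{lemma}

\begin{proof}
If $\ind\gamma\ge\ind\gamma'$, the connecting lemma creates a transverse intersection of $W^u(\gamma)$ with $W^s(\gamma')$, and the inclination lemma concludes. So let $j=\ind\gamma<\ind\gamma'$. Partial hyperbolicity gives $1\le j\le k-2$. By induction on the difference of the indices, it suffices to find an open subset of $\UU$, and a closed orbit $\gamma_0$ of index $j+1$, with $\gamma\prec\gamma_0$ on that subset.

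\smallskip
\emph{A neutral orbit.} Create a transverse connection from $\gamma'$ to $\gamma$, and then a connection from $\gamma$ to $\gamma'$. For large $m$ and $n$, two tiny perturbations on these connections produce a closed orbit that turns $m$ times near $\gamma$ and $n$ times near $\gamma'$. By Franks' lemma we can make the derivative of its Poincar\'e map equal to $S_2B'^nS_1B^m$. Here $B$ and $B'$ are the derivatives of the Poincar\'e maps of $\gamma$ and $\gamma'$, and $S_1,S_2$ may be chosen freely in small open sets independent of $m,n$.

The matrices $\wedge^iS$, for $S$ in an open set, span all endomorphisms of $\wedge^i\R^k$. By compactness we can therefore choose $S_1$, and then $S_2$, so that
$$
|\operatorname{tr}\wedge^i(S_2B'^nS_1B^m)|\ge c\,\|{\wedge^i}B'^n\|\,\|{\wedge^i}B^m\|\qquad\text{for all }i,
$$
with $c>0$ independent of $m,n$. Let $\chi_i$ and $\chi_i'$ be the logarithms of the moduli of the multipliers of $\gamma$ and $\gamma'$, in decreasing order. The corresponding numbers for the new orbit are then $m\chi_i+n\chi_i'+o(m+n)$. As $\chi_{j+1}<0<\chi'_{j+1}$, we can choose $m/n$ so that the $(j+1)$-th one is $o(m+n)$. Now make the multipliers real and of distinct moduli, and compose with small homotheties along the orbit. We get a closed orbit $\gamma_0$ whose $(j+1)$-th multiplier is $\pm1$.

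Make the modulus of this multiplier slightly larger than $1$, and pass to a nearby transitive flow. Use the connecting lemma to join the strong unstable manifold of $\gamma_0$, associated with the first $j$ multipliers, to $W^s(\gamma_0)$. Then smooth the flow, make the Poincar\'e map linear in a tiny neighborhood of $\gamma_0$, and bring the multiplier back to $\pm1$. This moves compact parts of the two strong manifolds arbitrarily little, so a kick restores the connection.

We now have coordinates $(u,y,w)\in\R^j\times\R\times\R^{k-j-1}$ in which the square of the Poincar\'e map is
$$
A(u,y,w)=(A^uu,\ \mu y,\ A^sw),\qquad\mu=1,
$$
with $A^u$ expanding and $A^s$ contracting. The connection gives a transition map $S$ sending a point $(u^*,0,0)$ to a point $(0,0,w^*)$. After another kick, the leading principal minors of $DS(u^*,0,0)$ of orders $j$ and $j+1$ are non-zero.

\smallskip
\emph{A blender.} Call \emph{disc of height $y$} a $C^1$ graph over $\{|u|\le\delta\}$, of slope less than $C$, through a point $(0,y,w)$ with $|w-w^*|<\delta$. By the condition on the minors, we can fix $C$ and $\delta$ so that the following holds for small $y$. The image under $S$ of the plane $\{(\cdot,y,0)\}$ contains a disc of some height $\varphi(y)$, where $\varphi(0)=0$ and $\varphi'(0)\ne0$.

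Fix a small $y^*>0$, and then $a>0$ much smaller than $y^*$. Compose $S$ with a small translation so that $\varphi(y^*)=2a$. Finally perturb $\mu$ to a number larger than $1$ and very close to $1$. Now $\gamma_0$ has index $j+1$. Consider the finitely many maps $H_n=S\circ A^n$ with $y^*/4a\le\mu^n\le2y^*/a$. All these integers $n$ tend to infinity as $\mu\to1$. The maps have two properties.
\begin{enumerate}
\item Every disc of height $y\in[a,3a]$ has a piece that some $H_n$ maps onto a disc of height close to $2a$. Indeed, choose $n$ with $\mu^ny\in[y^*,\mu y^*]$. The image under $A^n$ then contains a piece $C^1$-close to the plane $\{(\cdot,y^*,0)\}$ near $u^*$.
\item Along these pieces, $H_n$ preserves the graphs over the $(u,y)$-plane of suitably bounded slope. It at least doubles their radius, up to a radius $\delta'$ independent of $a$ and $\mu$. Indeed, $A^n$ flattens such graphs and expands them by at least $y^*/4a$, and the minor of order $j+1$ is non-zero.
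\end{enumerate}
Both properties persist for nearby flows. Suppose that an open invariant set contains a disc of height in $[a,3a]$. By (1), this disc contains a point whose orbit follows the maps $H_n$ forever. By (2), the open set contains a graph over the $(u,y)$-plane, of radius $\delta'$, centered at a point with $|u|,|y|\le4a$. Since $a$ is much smaller than $\delta'$, this graph meets $W^s_{\mathrm{loc}}(\gamma_0)$.

\smallskip
\emph{Reaching the blender from $\gamma$.} The map $y\mapsto\varphi(y^*y/2a)$ has an expanding fixed point at $2a$. So the map $H_n$ with $\mu^n$ closest to $y^*/2a$ has a hyperbolic fixed point $q$ of index $j+1$. Its $j$-dimensional strong unstable manifold contains a disc of height close to $2a$.

Pass to a nearby transitive flow and connect $W^u(\gamma)$ to the stable manifold of $q$. After a further small perturbation, $W^u(\gamma)$ is transverse there to the center-stable direction of $q$. By the inclination lemma, $W^u(\gamma)$ then contains a disc of height in $(a,3a)$. This is an open condition. Any open invariant set meeting $W^s(\gamma)$ contains discs $C^1$-close to that one, and so it meets $W^s(\gamma_0)$. Thus $\gamma\prec\gamma_0$ on an open set.
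\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\UU$ be a non-empty open set of partially hyperbolic flows without trapping regions. It suffices to find a non-empty open subset of mixing flows. We shrink $\UU$ several times. By Theorem B, we may assume that some hyperbolic closed orbit persists on $\UU$. Applying Theorem B and Lemma \ref{l.link} to the flows and to their inverses, we get:
\begin{itemize}
\item[$(**)$] given finitely many hyperbolic closed orbits that persist on an open subset of $\UU$, there is a smaller non-empty open set on which each of them has dense stable and unstable manifolds.
\end{itemize}

Suppose first that no flow in $\UU$ has hyperbolic closed orbits of different indices. By Franks' lemma, all closed orbits of all flows in $\UU$ are then hyperbolic. By Gan and Wen \cite{GW}, these non-singular flows satisfy Axiom A and the no-cycle condition. Having no trapping region, they are transitive Anosov flows. Among these, mixing is $C^1$-open and dense \cite{FMT}.

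Otherwise, we may assume that two orbits $\gamma_\pm$ with $\ind\gamma_+>\ind\gamma_-$ persist on $\UU$, and that $W^s(\gamma_+)$ and $W^u(\gamma_-)$ are always dense. Let $a$ and $b$ be their periods. For a point $p$ of a closed orbit, let $W^{uu}(p)$ and $W^{ss}(p)$ be the sets of points asymptotic to $p$, with the same phase, in the past and in the future.

The connecting lemma gives a transverse intersection of $W^u(\gamma_+)$ and $W^s(\gamma_-)$, of dimension at least $2$. A point of it lies in $W^{uu}(p_+)\cap W^{ss}(p_-)$ for some $p_\pm\in\gamma_\pm$. The dimensions of these two manifolds add up to at least $d$. A small time change near the point, varying along a direction of the intersection other than the flow, makes them transverse in $M$. A time change near $\gamma_+$ makes $a/b$ irrational, as in \cite{AAB}.

There is then $\eta>0$ such that, for all nearby flows $Y$ and all $|t|\le\eta$, compact parts of $Y^t(W^{uu}(p_+))$ and $W^{ss}(p_-)$ intersect transversally. Finitely many positive multiples of $a$ are $\eta/2$-dense modulo $b$. So, for all nearby $Y$ and every $m_0$, the set
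$$
\{ma+nb+t:\ m,n\ge m_0,\ |t|\le\eta\}
$$
contains a half-line, where $a,b$ now denote the periods for $Y$.

Let $U$ and $V$ be non-empty open sets. Replacing them by iterates, we may assume that $U$ meets $W^{ss}(p_+)$ and that $V$ meets $W^{uu}(p_-)$. By the inclination lemma, $Y^{ma}(U)$ and $Y^{-nb}(V)$ contain discs converging in the $C^1$ sense to the above compact parts of $W^{uu}(p_+)$ and $W^{ss}(p_-)$. Hence $Y^{ma+nb+t}(U)$ meets $V$ for all large $m,n$ and all $|t|\le\eta$. So $Y$ is topologically mixing.
\end{proof}

\begin{proof}[Proof of Theorem C]
In a given open set of diffeomorphisms, take a smooth one and suspend it. A nearby flow has a strong bundle, or a trapping region, exactly when its return map does. The return map depends continuously on the flow.

Conversely, every diffeomorphism near the return map of a smooth flow is the return map of a nearby flow (compare \cite[Lemma 4]{AAB}). To see this, approximate it by a very rapidly converging sequence of smooth diffeomorphisms, and apply the successive corrections as kicks in consecutive boxes of lengths proportional to $2^{-i}$. So the return maps of any open set of such flows contain an open set of diffeomorphisms. This gives Theorem B for diffeomorphisms.

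For Theorem A, statement $(**)$ gives an open set of diffeomorphisms $f$ with a hyperbolic periodic point $p$ whose orbit has dense stable and unstable manifolds. Since the manifold is connected, \cite[Theorem 4]{AC} shows that, for a generic such $f$, the manifolds $W^u(f^ip)$ and $W^s(f^{i'}p)$ intersect transversally for all $i,i'$. This is an open condition. Together with the density of the invariant manifolds and the inclination lemma, it implies topological mixing.
\end{proof}

\end{document}
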